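\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=25mm]{geometry}
\usepackage{mathtools}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pt}{\mathbb{P}_t}
\newcommand{\PH}{\mathbb{P}^H_t}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}

\title{Polylogarithmic confinement of a two-dimensional\\ random walk among moving traps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A simple random walk on $\Z^2$ moves through a Poisson cloud of independent random walks,
which kill it on contact or at a finite rate.
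We study its annealed law conditioned on survival up to time $t$.
The conditioned walk is known to be subdiffusive in dimension one,
and diffusive in dimensions six and higher when the killing is weak.
We treat the plane, the critical dimension for collisions, and prove that for all values of the parameters
the maximal displacement lies between $(\log t)^{1-o(1)}$ and $(\log t)^C$.
The proof rests on a cluster decomposition of the Laplace transform of the collision time,
which turns the signs of the excursions of the walk from a line into a long-range ferromagnet.
\end{abstract}

\section{Introduction}

A particle moving among traps is killed when it collides with one of them.
If it is still alive at a late time $t$, it must have behaved in an unusual way,
and the trapping problem asks what its path looks like.
When the traps move too, this is a question about collisions of independent random walks:
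the weight of a path is determined by the Laplace transform of the time it spends together with a trap.

For immobile Poissonian traps the answer is classical.
In the plane, the surviving particle stays in a ball of radius of order $t^{1/4}$ \cite{Bol,Szn}.
For traps that perform independent random walks,
Drewitz, G\"artner, Ram\'irez and Sun \cite{DGRS} found the leading order of the logarithm of the annealed survival probability,
which in the plane is a multiple of $-t/\log t$.
Their argument uses the Pascal principle of \cite{MOBC}, according to which no deterministic path survives better than a constant one;
related rearrangement inequalities are proved in \cite{DSS,PS}.
Much less is known about the surviving path.
On $\Z$, Athreya, Drewitz and Sun \cite{ADS1} showed that its maximal displacement lies between $ct^{1/3}$ and $t^{11/24+\varepsilon}$,
and \"Oz \cite{Oz} obtained the exponent $5/11$ in the upper bound for the Brownian model.
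In dimensions $d\geq6$, an invariance principle holds for small killing rates \cite{ADS3}.
We refer to \cite{ADS2} for a survey, which raises the problem of the path behaviour beyond dimension one,
and to \cite{BMB} for a non-rigorous treatment of dimensions $d\leq2$.
To the best of our knowledge, it has remained open whether the planar walk is subdiffusive.

We show that it is, and that it is in fact confined to a ball of polylogarithmic radius.
The model is the one of \cite{ADS1,DGRS}.
Fix $\kappa,\rho,\nu\in(0,\infty)$ and $\gamma\in(0,\infty]$.
Let $X$ be a continuous-time simple random walk on $\Z^2$ with jump rate $\kappa$ and $X_0=0$, and let $P$ be its law.
At time $0$, the sites carry independent Poisson numbers of traps with mean $\nu$.
Each trap performs an independent simple random walk with jump rate $\rho$,
and kills $X$ at rate $\gamma$ while the two occupy the same site.
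Let $P^Y_y$ be the law of a trap $Y$ started at $y$, and put $\mu\coloneqq\sum_{y\in\Z^2}P^Y_y$.
For a path $x=(x_s)_{s\leq t}$ and a Borel set $U\subset[0,t]$, define
\[
    \ell_U\coloneqq\int_U\one\{Y_s=x_s\}\,ds,
    \qquad
    F_U(x)\coloneqq\int\bigl(1-e^{-\gamma\ell_U}\bigr)\,d\mu,
\]
where $e^{-\gamma\ell}$ means $\one\{\ell=0\}$ if $\gamma=\infty$.
We drop the subscript when $U=[0,t]$.
Averaged over the traps, the path $x$ survives up to time $t$ with probability $e^{-\nu F(x)}$.
Hence the annealed law of the walk conditioned on survival is
\[
    \Pt(dX)\coloneqq Z_t^{-1}e^{-\nu F(X)}P(dX),
    \qquad
    Z_t\coloneqq\int e^{-\nu F(X)}P(dX).
\]

\begin{thm}\label{thm:upper}
    There is an absolute constant $C_*$ such that, for all $\kappa,\rho,\nu\in(0,\infty)$, $\gamma\in(0,\infty]$ and $k\geq1$,
    \[
        \Pt\Bigl(\sup_{s\leq t}|X_s|\leq(\log t)^{C_*}\Bigr)\geq1-t^{-k}
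    \]
    for all sufficiently large $t$.
\end{thm}

The second result shows that a power of $\log t$ is the correct scale.

\begin{thm}\label{thm:lower}
    There is $c=c(\kappa,\rho,\nu,\gamma)>0$ such that, for all $k\geq1$ and all sufficiently large $t$,
    \[
        \Pt\Bigl(\sup_{s\leq t}|X_s|\geq\frac{c\log t}{\sqrt{\log\log t}}\Bigr)\geq1-t^{-k}.
    \]
\end{thm}

Thus moving traps confine the planar walk far more strongly than immobile ones.
We do not determine the optimal power of $\log t$, and we make no claim about dimensions $3$, $4$ and $5$.

Clusters of collisions appear in the recent work of Nakajima and Noda \cite{NN} on the collision measure of two planar random walks.
They expand its Laplace transform over collision times and group these times into clusters.
Each cluster is then summed as a whole, with the logarithmic size given by the Erd\H{o}s--Taylor theorem \cite{ET},
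and the positions of different clusters are governed by the heat kernel.
In their language of clusters, $F$ has the following heuristic picture.
Single clusters produce the leading term of order $t/\log t$, which does not depend on the path.
A trap that meets the walk in two clusters, near times $u$ and $v$, can kill it only once.
The walk therefore gains by being close to its own past, through an effective energy of order
\[
    \frac{1}{(\log t)^2}\iint\frac{|X_v-X_u|^2}{|v-u|^2}\,du\,dv .
\]
This is the energy of a logarithmically correlated field, whose maximum is polylogarithmic.

What prevents a direct use of this picture is that the terms of the expansion have alternating signs
and are much larger than the effect we want to detect.
We remove the signs by a reflection argument.
We fold the plane along a line, and put two collisions in the same cluster if they occur during the same excursion of the trap from that line.
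All coefficients then become non-negative,
and the sides on which the walk makes its excursions form a ferromagnet (Proposition~\ref{prop:cluster}).
Traps that meet the walk at two separated times give lower bounds on its couplings.
The folding is the two-point rearrangement familiar from work on the Pascal principle.
The use of a reflection to embed a ferromagnet goes back to cluster algorithms \cite{ES,Wol};
see \cite{CP} for applications to random surfaces.

Section~\ref{sec:prelim} contains estimates for a single trap.
In Section~\ref{sec:survival} we extract some first information on the path from the survival probability.
Section~\ref{sec:cluster} gives the cluster decomposition.
It is used in Section~\ref{sec:subdiff} to prove subdiffusive bounds,
and in Section~\ref{sec:blocks} to compare the positions of the walk over all longer time scales.
The two theorems are deduced in Section~\ref{sec:proof}.
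Appendix~\ref{sec:CW} contains an estimate for the Curie--Weiss model.

\medskip
\textbf{Notation and conventions.}
\begin{enumerate}[leftmargin=*, label=\textup{(\arabic*)}]
    \item By a linear change of time we assume $\rho=1$.
    We write $L\coloneqq\log t$, and $t$ is always sufficiently large.
    \item For $x=(x^1,x^2)\in\R^2$ we put $|x|\coloneqq\max\{|x^1|,|x^2|\}$; the unit coordinate vectors are $e_1,e_2$.
    For a set of times $U$, its Lebesgue measure is $|U|$. Cardinality is denoted by $\#$.
    \item We write $p_s(x)\coloneqq P^Y_0(Y_s=x)$ and $\mu[\,\cdot\,]$ for integration with respect to $\mu$.
    We use repeatedly that $\mu(Y_s=x)=1$, and that given $Y_s=x$ the future and the time-reversed past of $Y$
    are independent walks started at $x$.
    \item The oscillation of the walk is
    $\omega(T)\coloneqq\max\{|X_v-X_u| : u,v\in[0,t],\ |v-u|\leq T\}$.
    \item The constants $c,C$ and those implied by $\lesssim$, $\gtrsim$, $\asymp$ and $O(\cdot)$ may depend on $\kappa,\nu,\gamma$.
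    Absolute constants do not.
    \item An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has $\Pt$-probability $O(t^{-k})$ for every $k$.
\end{enumerate}

\section{Preliminary results}\label{sec:prelim}

\subsection{Random walk estimates}

By the local central limit theorem \cite[Chapter~2]{LL}, uniformly in $s\geq1$ and $x\in\Z^2$,
\begin{equation}\label{eq:LCLT}
    p_s(x)=\frac{1}{\pi s}\exp\Bigl(-\frac{(x^1)^2+(x^2)^2}{s}\Bigr)+O(s^{-2}).
\end{equation}
Moreover, $p_s(x)\leq p_s(0)$ and $\int_0^tp_s(0)\,ds=L/\pi+O(1)$.
We also use the standard bounds
\begin{equation}\label{eq:smallball}
    e^{-Ct/R^2}\leq P\Bigl(\sup_{s\leq t}|X_s|\leq R\Bigr)\leq Ce^{-ct/R^2},
    \qquad 1\leq R\leq\sqrt t.
\end{equation}

\begin{lem}\label{lem:rw}
    \begin{enumerate}[label=\textup{(\roman*)}]
        \item Let $K\geq1$. There is $c_K>0$ such that, for all large $s$ and all $x,y\in\Z^2$ with $x^1,y^1\geq1$ and $|x|,|y|\leq K\sqrt s$,
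        \[
            P^Y_x\bigl(Y_s=y,\ Y^1>0\text{ on }[0,s]\bigr)\geq c_K\,x^1y^1s^{-2}.
        \]
        \item If $L\leq R\leq t$ and $|y|\geq2R$, then $P^Y_y(|Y_s|>R\text{ for all }s\leq t)\gtrsim1/L$.
    \end{enumerate}
\end{lem}

\begin{proof}
    (i) The two coordinates are independent, and their transition function $q_s$ satisfies the Bessel recursion
    $q_s(k-1)-q_s(k+1)=4kq_s(k)/s$.
    By the reflection principle, the first coordinate contributes
    \[
        q_s(x^1-y^1)-q_s(x^1+y^1)=\frac4s\sum_kk\,q_s(k),
    \]
    where $k$ runs from $|x^1-y^1|+1$ to $x^1+y^1-1$ in steps of two.
    These values of $k$ add up to $x^1y^1$, and $q_s(k)$ is of order $s^{-1/2}$ for $|k|\leq2K\sqrt s$.

    (ii) The claim is clear if $|y|>t^{3/2}$.
    Otherwise, by \cite[Proposition~6.4.1]{LL}, the walk leaves the disc of radius $t^2$ before entering the disc of radius $3R/2$
    with probability $\gtrsim1/L$.
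    The probability that it leaves the former disc by time $t$ is at most $e^{-t}$.
\end{proof}

The next lemma bounds the cost of following a corridor whose shape changes at a diffusive speed.

\begin{lem}\label{lem:corridor}
    For every $\Lambda\geq1$ there are $c_\Lambda,C_\Lambda,w_\Lambda>0$ with the following property.
    Let $\psi\colon[0,S]\to\R^2$ and $w\colon[0,S]\to[w_\Lambda,\infty)$ be Lipschitz functions with
    $|\psi'|,|w'|\leq\Lambda/w$ almost everywhere and $\psi(0)\in\Z^2$. Then
    \[
        P^Y_{\psi(0)}\bigl(|Y_s-\psi(s)|\leq w(s)\text{ for all }s\leq S\bigr)
        \geq c_\Lambda\exp\Bigl(-C_\Lambda\int_0^Sw(s)^{-2}\,ds\Bigr).
    \]
    If also $\psi(S)\in\Z^2$ and $S\geq w(S)^2/\Lambda$, the condition $Y_S=\psi(S)$ can be added to the event,
    provided that the right-hand side is divided by $w(S)^2$.
\end{lem}

\begin{proof}
    Let $\eta\leq1/\Lambda$ be small.
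    Cut $[0,S]$ at the times $s_0=S$, $s_{i+1}=s_i-\eta w(s_i)^2$, so that only the piece containing $0$ can be incomplete.
    On each piece, $w$ and $\psi$ vary by at most $w(s_i)/100$.
    The number of pieces is thus at most $1+C_\Lambda\int_0^Sw^{-2}$.
    Consider a complete piece and a walk that starts it within distance $w/10$ of $\psi$.
    By the local central limit theorem and the reflection principle in each coordinate,
    the walk stays in the corridor and ends at any prescribed site within distance $w/10$ of $\psi$
    with probability at least $c_\Lambda w^{-2}$.
    On the incomplete piece, the walk stays within distance $w/20$ of $\psi(0)$ with probability bounded below.
    Both claims follow from the Markov property, by summing over the intermediate positions.
\end{proof}

\subsection{Collisions at two separated times}

Attach to each trap an independent Poisson process of rate $\gamma$ on $[0,t]$, and call its points \emph{rings}.
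If $\gamma=\infty$, every time is a ring.
We keep the notation $\mu$ for traps together with their rings.
A trap \emph{kills} a path $x$ at time $s$ if $s$ is a ring and $Y_s=x_s$.
With this terminology, $F_U(x)$ is the $\mu$-measure of the traps that kill $x$ at some time in $U$, for $U$ an interval or the complement of one.

The collisions of a trap with any given path have logarithmic total duration.
Up to a power of $L$, this allows us to replace each of two groups of collisions by a single collision.

\begin{lem}\label{lem:two}
    Let $x$ be a path, let $U,V\subset[0,t]$ be disjoint Borel sets, and let $\cG$ be a measurable set of trap trajectories. If
    \[
        m\coloneqq\int_U\int_V\mu(\cG,\ Y_u=x_u,\ Y_v=x_v)\,dv\,du\geq t^{-3},
    \]
    then the traps in $\cG$ that kill $x$ both at a time in $U$ and at a time in $V$ have $\mu$-measure $\gtrsim L^{-6}m$.
\end{lem}

\begin{proof}
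    The Markov property and $\int_0^tp_s(0)\,ds\leq L$ give $\mu[\ell^k]\leq k!\,tL^{k-1}$ for all $k\geq1$.
    Taking $k=\lfloor L\rfloor$, we get
    \[
        \mu[\ell^2;\ \ell>L^3]\leq L^{-3k}\mu[\ell^{k+2}]\leq4tL^3(2/L)^k\leq t^{-4}.
    \]
    Given $Y$, the two killings occur with probability at least $(1-e^{-\gamma\ell_U})(1-e^{-\gamma\ell_V})$.
    On $\{\ell\leq L^3\}$ this is $\gtrsim L^{-6}\ell_U\ell_V$, by concavity.
    Since $m=\mu[\ell_U\ell_V;\ \cG]$, the lemma follows.
\end{proof}

\section{Consequences of the survival probability}\label{sec:survival}

The aim of this section is the following proposition.
Its second part provides one diffusive box in which the walk spends a long time.

\begin{prop}\label{prop:first}
    \begin{enumerate}[label=\textup{(\roman*)}]
        \item We have $d\Pt/dP\leq\exp(CtL^{-2}\log L)$. In particular, $\sup_{s\leq t}|X_s|\leq t^2$ w.o.p.
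        \item Let $\delta\in(0,1)$. W.o.p., there are integers $s_0\in[0,t]$ and $\tau\in[t^{1-\delta},4t]$ and a site $z_0$ such that
        \[
            \bigl|\{s\in[0,t] : |s-s_0|\leq\tau,\ |X_s-z_0|\leq2\sqrt\tau\}\bigr|\geq\tau/30.
        \]
    \end{enumerate}
\end{prop}

We need two lemmas, which are quantitative versions of arguments in \cite{DGRS}.
In the first, all collisions after the first killing are summed as one cluster.
Put
\[
    G(x)\coloneqq\sup_{u\leq t}\int_0^{t-u}p_s(x_{u+s}-x_u)\,ds\leq\frac L\pi+O(1).
\]

\begin{lem}\label{lem:one}
    Every path $x$ satisfies $F(x)\geq t/(\gamma^{-1}+G(x))$.
\end{lem}

\begin{proof}
    Let $\zeta$ be the first time at which the trap kills $x$. Then
    \[
        t=\mu[\ell]=\mu\bigl[\ell_{[0,\min\{\zeta,t\}]}\bigr]+\mu\bigl[\ell_{[\zeta,t]};\ \zeta<t\bigr].
    \]
    The first term equals $\gamma^{-1}F(x)$.
    By the strong Markov property at $\zeta$, the second is at most $G(x)F(x)$.
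\end{proof}

\begin{lem}\label{lem:Z}
    We have $\log Z_t\geq-\nu\pi t/L-CtL^{-2}\log L$.
\end{lem}

\begin{proof}
    Let $q$ be the $\mu$-measure of the traps that visit $[-L,L]^2$ by time $t$.
    The $\mu$-integral of the time spent at the origin during $[0,t+t/L]$ equals $t+t/L$.
    By the strong Markov property at the first visit to the box and \eqref{eq:LCLT},
    \[
        t+t/L\geq q\min_{|y|\leq L}\int_{L^2}^{t/L}p_s(y)\,ds\geq q\Bigl(\frac{L-3\log L}{\pi}-C\Bigr).
    \]
    Thus $q\leq\pi t/L+CtL^{-2}\log L$.
    Every path that stays in the box has $F\leq q$, and \eqref{eq:smallball} gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:first}]
    Lemma~\ref{lem:one} gives $F\geq\pi t/L-Ct/L^2$, and (i) follows from Lemma~\ref{lem:Z}.

    The same two lemmas show that $G(X)\leq(1-\delta/2)L/\pi$ has $\Pt$-probability at most $e^{-\nu\delta t/L}$.
    So w.o.p.\ there is $u$ with
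    \[
        \int_0^{t-u}p_s(X_{u+s}-X_u)\,ds>(1-\delta/2)\frac L\pi .
    \]
    The range $s\leq t^{1-\delta}$ contributes at most $(1-\delta)L/\pi+O(1)$.
    The remaining range is covered by at most $2\delta L$ intervals $[\tau_0,2\tau_0]$ with $\tau_0\in[t^{1-\delta},t]$,
    so one of them contributes at least $1/20$.
    By \eqref{eq:LCLT}, the times in this interval with $|X_{u+s}-X_u|>3\sqrt{\tau_0}$ contribute at most $1/100$,
    and the integrand is at most $1/(3\tau_0)$.
    The other times therefore have measure at least $3\tau_0/25$.
    Take $s_0=\lfloor u\rfloor$, $\tau=\lceil3\tau_0\rceil$ and $z_0=X_u$.
\end{proof}

\section{Cluster decomposition}\label{sec:cluster}

\subsection{The signs of the excursions}

Fix $e\in\{\pm e_1,\pm e_2\}$ and $a\in\Z$.
Let $H\coloneqq\{x : x\cdot e=a\}$, and let $\vartheta$ be the reflection in $H$.
The \emph{fold} $\bar x$ of a site $x$ is the element of $\{x,\vartheta x\}$ with $\bar x\cdot e\geq a$,
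and the \emph{height} of $x$ is $|x\cdot e-a|$.
An \emph{excursion} of a path is a maximal subinterval of $[0,t]$ on which the path is not in $H$.

Write $\xi\coloneqq\bar X$ for the folded walk and $\cX$ for its finite set of excursions.
The walk is determined by $\xi$ and by $\sigma\in\{\pm1\}^{\cX}$,
where $\sigma_\alpha$ is the sign of $X\cdot e-a$ on the excursion $\alpha$.
To treat the first excursion like the others, let $\PH$ be the average of $\Pt$ and its image under $\vartheta$.
Then $\Pt\leq2\PH$, and the two laws agree on $\vartheta$-invariant events.

A \emph{contact} of a trap with $\xi$ is a ring $s$ such that $\bar Y_s=\xi_s$.
If an excursion of the trap contains a contact, we call the set of all contacts in this excursion a \emph{cluster}.
The \emph{support} of a cluster is the set of $\alpha\in\cX$ that it meets.
For $\emptyset\neq A\subset\cX$, define the coupling
\[
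    J(A)\coloneqq\frac\nu2\,\mu\bigl(\text{no contact in $H$, and exactly one cluster, whose support is $A$}\bigr).
\]
It depends on the walk only through $\xi$.

We call a function of $\sigma$ \emph{ferromagnetic} if it is a linear combination, with non-negative coefficients, of the functions
$\one\{\sigma\text{ is constant on each block of }\mathcal P\}$, where $\mathcal P$ runs over the partitions of $\cX$.
Products of ferromagnetic functions are ferromagnetic.
If $g$ is one of these indicators and $c\geq0$, then $e^{cg}=1+(e^c-1)g$ is ferromagnetic.

\begin{prop}\label{prop:cluster}
    Under $\PH$, the conditional law of $\sigma$ given $\xi$ is proportional to
    \[
        f(\sigma)\exp\Bigl(\sum_{A}J(A)\,\one\{\sigma\text{ is constant on }A\}\Bigr),
    \]
    where $f$ is a ferromagnetic function depending on $\xi$.
\end{prop}

\begin{proof}
    Reflecting one excursion preserves both the symmetrised law of the free walk and the measure $\mu$.
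    So, given the folded paths, the signs of the excursions of the free walk and of a trap are independent and uniform.
    Since $F(\vartheta X)=F(X)$, the conditional law of $\sigma$ is proportional to $e^{-\nu F(X)}$.

    Only traps with a contact can kill $X$. Their $\mu$-measure is finite and depends only on $\xi$.
    Consider such a trap, and condition on its fold and its rings.
    If it has a contact in $H$, it kills $X$.
    Otherwise it has $k\geq1$ clusters, with supports $A_1,\dots,A_k$, say.
    It then fails to kill $X$ if and only if, for each $i$, every excursion in $A_i$ has the sign opposite to
    that of the trap excursion carrying the $i$-th cluster.
    The latter signs are independent and uniform. Therefore
    \[
        F(X)=\mu(\text{there is a contact})
        -\mu\Bigl[2^{-k}\prod_{i=1}^k\one\{\sigma\text{ is constant on }A_i\};\ k\geq1,\ \text{no contact in }H\Bigr].
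    \]
    After multiplication by $-\nu$, the traps with $k=1$ give the sum in the statement.
    Those with $k\geq2$ give a finite non-negative combination of indicators of the kind described above,
    and its exponential is ferromagnetic.
\end{proof}

\begin{cor}\label{cor:peierls}
    Given $\xi$, let $\cE\subset\cX$ and $\epsilon\in\{\pm1\}^{\cE}$. Then
    \[
        \PH(\sigma=\epsilon\text{ on }\cE\mid\xi)
        \leq\exp\Bigl(-\sum_{\substack{A\subset\cE\\ \epsilon\text{ is not constant on }A}}J(A)\Bigr)\,
        \PH(\sigma=1\text{ on }\cE\mid\xi).
    \]
\end{cor}

\begin{proof}
    Absorb the terms with $A\not\subset\cE$ into $f$, which remains ferromagnetic.
    It suffices to show that the sum of $f(\sigma)$ over $\{\sigma=\epsilon\text{ on }\cE\}$ is largest when $\epsilon=1$.
    For the indicator of a partition with $b$ blocks disjoint from $\cE$, this sum is $0$ or $2^b$,
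    and it is $2^b$ when $\epsilon=1$.
\end{proof}

\subsection{The number of jumps}

Call a path \emph{slow} if it makes at most $L^2$ jumps in every time interval of length one.
A path is slow if and only if its fold is.

\begin{prop}\label{prop:slow}
    W.o.p., the walk is slow.
\end{prop}

\begin{proof}
    Let $I=[u,u+1]\subset[0,t]$, let $N$ be the number of jumps in $I$, and put $n=L^2/2$.
    It is enough to bound $\Pt(N\geq n)$ uniformly in $u$.
    Fix $x,y\in\Z^2$.
    If $|x^1-y^1|\geq2$, apply Corollary~\ref{cor:peierls} with $e=e_1$, $a=\lfloor(x^1+y^1)/2\rfloor$,
    and $\cE$ the set of excursions containing $u$ or $u+1$.
    Since $N$ and $X^2$ are functions of $\xi$, we obtain
    \[
        \Pt(X_u=x,\ X_{u+1}=y,\ N\geq n)
        \leq2\,\Pt\bigl(|X^1_{u+1}-X^1_u|\leq1,\ X^2_u=x^2,\ X^2_{u+1}=y^2,\ N\geq n\bigr).
    \]
    This inequality is trivial if $|x^1-y^1|\leq1$.
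    The same argument in the second coordinate bounds the right-hand side by
    $4\,\Pt(|X_{u+1}-X_u|\leq1,\ N\geq n)$.

    Now condition on the path outside the interior of $I$, and assume $|X_{u+1}-X_u|\leq1$.
    We have $F_{I^c}\leq F\leq F_{I^c}+F_I$.
    Also $F_I\leq2+N$, because a trap that meets the walk during $I$ is on its site at time $u$, jumps onto it, or is jumped onto.
    Under the bridge of the free walk, $N$ has bounded mean and $N\geq n$ has probability at most $Ce^{-n}$.
    By Jensen's inequality, the conditional law of the path on $I$ has a bounded density with respect to this bridge.
    Hence $\Pt(X_u=x,\ X_{u+1}=y,\ N\geq n)\leq Ce^{-L^2/2}$.
    By Proposition~\ref{prop:first}(i), we only need to sum over $|x|,|y|\leq t^2$.
\end{proof}

\section{Subdiffusive bounds}\label{sec:subdiff}

For an integer $R$, put $T_R\coloneqq\lfloor(R/400)^2\rfloor$.
The main result of this section says that the walk is at most diffusive,
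and that it moves much less than its diameter $R$ in a time of order $R^2$.

\begin{prop}\label{prop:subdiff}
    There is an absolute constant $\delta\in(0,1)$ such that the following hold w.o.p.
    \begin{enumerate}[label=\textup{(\roman*)}]
        \item $\omega(t)\leq100\sqrt t$.
        \item For every integer $R\in[L^{151},100\sqrt t\,]$, if $\omega(t)\leq R$, then $\omega(T_R)\leq80R^{1-\delta}$.
    \end{enumerate}
\end{prop}

Both parts come from one estimate: a walk that spends a long time on one side of a line does not go far into the other side.
Set $K\coloneqq500$ and let $\delta\in(0,1/20]$.
Consider a direction $e\in\{\pm e_1,\pm e_2\}$, a site $z$, an integer $s_0\in[0,t]$, and positive integers $T,\tau,r$ with
\[
    L^{300}\leq T\leq5t,\qquad T^{1-\delta}\leq r^2\leq\tau\leq T.
\]
We say that the walk makes a \emph{crossing} with these parameters if all of the following hold.
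\begin{enumerate}[label=(\alph*)]
    \item Either $T\geq t$, or $|X_s-z|\leq K\sqrt T$ for all $s\leq t$.
    \item The set $V$ of times $v\in[0,t]$ such that $|v-s_0|\leq\tau$, $|X_v-z|\leq K\sqrt\tau$ and $(X_v-z)\cdot e\leq-10r$
    has measure at least $\tau/K$.
    \item There is $u\in[0,t]$ such that $|u-s_0|\leq T$, $|X_u-z|\leq K\sqrt\tau$ and $(X_u-z)\cdot e\geq10r$.
\end{enumerate}

\begin{lem}\label{lem:crossing}
    There is an absolute constant $\delta\in(0,1/20]$ such that, w.o.p., there is no crossing with any choice of the parameters.
\end{lem}

\begin{proof}
    By Proposition~\ref{prop:first}(i), only polynomially many choices of the parameters are relevant.
    Fix one, let $H$ be the line through $z$ orthogonal to $e$, and choose coordinates in which $z=0$ and $e=e_1$.
    In view of Proposition~\ref{prop:slow}, it suffices to prove that
    \begin{equation}\label{eq:crossgoal}
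        \PH(\text{crossing}\mid\xi)\leq e^{-L^2}
    \end{equation}
    for every slow folded path $\xi$ that satisfies (a).

    Put $b(s)\coloneqq(\tau+|s-s_0|)^{1/2}$. For $j=0,\dots,5$, define
    \begin{align*}
        I_j&\coloneqq\{s\in[0,t] : |s-s_0|\leq(1+3j)T\},\\
        D_j&\coloneqq\{(s,x) : s\in I_j,\ x^1\geq(10-j)r,\ |x|\leq k_jb(s)\}.
    \end{align*}
    Here $k_0=K$, and each $k_{j+1}$ is an absolute constant, chosen sufficiently large in terms of $k_j$.
    Let $\cE_j$ be the set of excursions of $\xi$ containing a time $s$ with $(s,\xi_s)\in D_j$.
    Let $\cG_j$ be the set of trap trajectories such that $(s,Y_s)\in D_j$ for all $s\in I_j$ and $\bar Y_s\neq\xi_s$ for all $s\in[0,t]\setminus I_j$.
    A trap in $\cG_j$ has no contact in $H$ and at most one cluster, whose support is contained in $\cE_j$.

    \medskip
    \emph{Step 1: each visit lasts a long time.}
    Let $j\leq4$.
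    If $(u,\xi_u)\in D_j$ and $s\in[0,t]$ satisfies $|s-u|\leq r/(4L^2)$, then $|\xi_s-\xi_u|\leq r$, because $\xi$ is slow.
    Hence $(s,\xi_s)\in D_{j+1}$.
    So every excursion in $\cE_j$ spends time at least $r/(4L^2)$ in $D_{j+1}$. In particular,
    \begin{equation}\label{eq:count}
        \#\cE_4\leq CTL^2/r<T^{2/3}.
    \end{equation}

    \medskip
    \emph{Step 2: a trap through two given points.}
    Let $j\leq4$, $(u,x)\in D_j$ and $(v,y)\in D_0$, with $|v-s_0|\leq\tau$ and $|u-v|\geq\tau/(4K)$.
    We claim that
    \begin{equation}\label{eq:through}
        \mu(\cG_{j+1},\ Y_u=x,\ Y_v=y)\gtrsim L^{-2}r^{-2}T^{-C_0\delta},
    \end{equation}
    where $C_0$ is an absolute constant that does not depend on $\delta$.

    Let $\chi$ be the function with $\chi(u)=x$ and $\chi(v)=y$ that is affine between $u$ and $v$ and constant on either side. Put
    \[
        w(s)\coloneqq\tfrac12\bigl(r^2+\min\{|s-u|,|s-v|\}\bigr)^{1/2},
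        \qquad
        \psi(s)\coloneqq\chi(s)+(4K+1)\bigl(w(s)-\tfrac r2\bigr)e_1.
    \]
    Then $\psi(u)=x$, $\psi(v)=y$ and $w(u)=w(v)=r/2$.
    Both $b(u)^2$ and $b(v)^2$ are at most $2\tau+|u-v|\leq(8K+1)|u-v|$.
    So $|x-y|\leq C_j|u-v|^{1/2}$ with $C_j$ depending only on $k_j$.
    Using $|s-v|\leq b(s)^2$, we deduce
    \[
        |\chi(s)-y|\leq C_j|s-v|^{1/2}\leq C_jb(s),\qquad |y|\leq2Kb(s),\qquad w(s)\leq b(s).
    \]
    Every point within distance $w(s)$ of $\psi(s)$ has first coordinate at least
    \begin{equation}\label{eq:height}
        (10-j)r-\tfrac r2+4K\bigl(w(s)-\tfrac r2\big).    \end{equation}
    The corridor of width $w$ around $\psi$, over the time interval $I_{j+1}$, is therefore contained in $D_{j+1}$.

    Between $u$ and $v$ we have $w^2\leq(4K+1)|u-v|$, so $|\psi'|,|w'|\leq\Lambda/w$ for an absolute constant $\Lambda$.
    Moreover, $|u-v|\geq(r/2)^2/K$, and
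    \[
        \int_{I_{j+1}}w^{-2}\,ds\leq16\log(1+32T/r^2)\leq16\delta\log T+C.
    \]
    Apply Lemma~\ref{lem:corridor} between $u$ and $v$, and on each of the two outer parts of $I_{j+1}$, reversing time on the earlier one.
    The traps with $Y_u=x$ and $Y_v=y$ that stay in the corridor during $I_{j+1}$ thus have measure $\gtrsim r^{-2}T^{-C_0\delta}$.

    Suppose that an endpoint $s$ of $I_{j+1}$ lies in $(0,t)$.
    Then $T<t$, so $\xi$ and $\vartheta\xi$ stay in $[-K\sqrt T,K\sqrt T]^2$ by (a).
    As $s$ is at distance at least $3T$ from $u$ and $v$, we have $w(s)-r/2\geq\sqrt T/2$,
    and \eqref{eq:height} gives $Y^1_s\geq2K\sqrt T$.
    By Lemma~\ref{lem:rw}(ii), the trap avoids that box beyond this endpoint with conditional probability $\gtrsim1/L$.
    There are at most two such endpoints, and \eqref{eq:through} follows.
    From now on we fix $\delta\coloneqq1/(20(C_0+1))$.

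    \medskip
    \emph{Step 3: energy against entropy.}
    Let $\sigma$ be a sign configuration that gives a crossing,
    and let $n_j$ be the number of excursions in $\cE_j$ with sign $+1$.
    By (c), $n_0\geq1$.
    By \eqref{eq:count}, there is $j\in\{0,2\}$ such that
    \begin{equation}\label{eq:select}
        n_{j+2}\leq T^{1/3}n_j .
    \end{equation}
    Write $n=n_j$. Let $U$ be the set of times $u$ that lie in an excursion with sign $+1$ and satisfy $(u,\xi_u)\in D_{j+1}$.
    Step~1 gives $|U|\geq nr/(4L^2)$.
    The times $v\in V$ lie in excursions with sign $-1$ and satisfy $(v,\xi_v)\in D_0$.
    For each $u\in U$, those with $|u-v|\geq\tau/(4K)$ have measure at least $\tau/(2K)$.
    By Step~2 and $\tau\geq r^2$,
    \[
        \int_U\int_V\mu(\cG_{j+2},\ Y_u=\xi_u,\ Y_v=\xi_v)\,dv\,du\gtrsim nL^{-4}rT^{-C_0\delta}\geq nL^{-4}T^{9/20}.
    \]
    A trap in $\cG_{j+2}$ that kills $\xi$ in both $U$ and $V$ has exactly one cluster.
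    Its support is a subset of $\cE_{j+2}$ on which $\sigma$ is not constant.
    Since $T\geq L^{300}$, Lemma~\ref{lem:two} yields
    \[
        \sum_{\substack{A\subset\cE_{j+2}\\ \sigma\text{ is not constant on }A}}J(A)\geq cnL^{-10}T^{9/20}\geq nT^{2/5}.
    \]
    By Corollary~\ref{cor:peierls}, the restriction of $\sigma$ to $\cE_{j+2}$ has conditional probability at most $\exp(-nT^{2/5})$.
    For given $j$ and $n$, \eqref{eq:count} and \eqref{eq:select} show that the number of such restrictions is at most
    $(T^{2/3}+1)^{nT^{1/3}}\leq\exp(nLT^{1/3})$. Hence
    \[
        \PH(\text{crossing}\mid\xi)\leq2\sum_{n\geq1}\exp\bigl(nLT^{1/3}-nT^{2/5}\bigr)\leq e^{-L^2},
    \]
    which is \eqref{eq:crossgoal}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:subdiff}]
    Let $\delta$ be as in Lemma~\ref{lem:crossing}.
    We work on the event that there is no crossing and that Proposition~\ref{prop:first}(ii) holds with $\delta/2$.

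    (i) Take $s_0,\tau,z_0$ from that proposition, and put $T=\lceil4t\rceil$ and $r=\lfloor\sqrt\tau\rfloor$.
    Suppose that the walk goes farther than $23r$ from $z_0$.
    It also comes within $3r$ of $z_0$, and it moves by unit steps.
    So there are $u$ and $e$ with $|X_u-z_0|=(X_u-z_0)\cdot e=23r$.
    This is a crossing with $z=z_0+13re$, a contradiction.
    Thus $\omega(t)\leq46r\leq100\sqrt t$.

    (ii) Put $T=\tau=T_R$ and $r=\lceil T^{(1-\delta)/2}\rceil$.
    Then $L^{300}\leq T\leq t/16$ and $R\leq K\sqrt T$.
    For an integer $s_0\in[0,t]$, the interval $W=[s_0-T,s_0+T]\cap[0,t]$ has length at least $T$.
    Let $m\in\Z$ be a median of $X^1$ on $W$, and suppose that $X^1_u\geq m+20r$ for some $u\in W$.
    Choose a site $z$ in the range of the walk with $z^1=m+10r$.
    The whole path is within $R$ of $z$, so we have a crossing with $e=e_1$, again a contradiction.
    The same applies in the other three directions.
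    So the oscillation of $X$ on $W$ is at most $40r\leq80R^{1-\delta}$.
    Any two times at distance at most $T$ lie in a common interval $W$, which proves (ii).
\end{proof}

\section{Comparison of block averages}\label{sec:blocks}

On time scales much longer than the square of the diameter, the counting in Lemma~\ref{lem:crossing} is too crude,
because the number of excursions grows while the energy gain does not.
In this section we use a Curie--Weiss estimate in its place.

\begin{prop}\label{prop:blocks}
    W.o.p., the following holds for every integer $R\in[L^{19},100\sqrt t\,]$:
    if $\omega(t)\leq R$ and $\omega(T_R)\leq R/(4L^2)$, then $\omega(t)\leq21R/L$.
\end{prop}

Fix such an $R$, and put
\[
    T\coloneqq T_R\asymp R^2,\qquad h\coloneqq R/L^2,\qquad \mathcal K\coloneqq\{1,\dots,\lfloor t/T\rfloor-1\}.
\]
Let $H$ be the line $\{x^1=a\}$, and translate the coordinates so that $a=0$.
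Call a folded path $\xi$ \emph{regular} if it stays in $[0,R]\times[-R,R]$ and $|\xi_v-\xi_u|\leq h/4$ whenever $|v-u|\leq T$.
For a regular $\xi$, call $k\in\mathcal K$ \emph{high} if $\xi^1_{kT}\geq h$.
In this case $\xi^1\geq3h/4$ on $[(k-1)T,(k+1)T]$, so this interval lies in one excursion, which we denote by $\alpha(k)$.

\begin{lem}\label{lem:coupling}
    Let $\xi$ be regular, and let $\mathcal N\subset\mathcal K$ consist of $n$ consecutive integers.
    For $\alpha\in\cX$, let $n_\alpha$ be the number of high $k\in\mathcal N$ with $\alpha(k)=\alpha$. Then
    \[
        J(\{\alpha,\alpha'\})\gtrsim R^2L^{-16}\,\frac{n_\alpha n_{\alpha'}}{n^2},\qquad\alpha\neq\alpha'.
    \]
\end{lem}

\begin{proof}
    Let $k<k'$ be high elements of $\mathcal N$ with $\alpha(k)\neq\alpha(k')$. Then $3\leq k'-k\leq n$.
    Let $\cG$ be the set of trap trajectories such that
    \begin{itemize}
        \item $Y^1>0$ on $[(k-1)T,(k'+1)T]$,
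        \item $Y^1>R$ on $[(k+1)T,(k'-1)T]$,
        \item $|Y|>R$ on $[0,(k-1)T]\cup[(k'+1)T,t]$.
    \end{itemize}
    Let $U$ and $V$ be the intervals of length $T$ centred at $kT$ and $k'T$, and fix $u\in U$ and $v\in V$.
    Put $Q\coloneqq([2R,3R]\times[-R,R])\cap\Z^2$.
    We bound $\mu(\cG,\ Y_u=\xi_u,\ Y_v=\xi_v)$ from below by requiring the trap to be in $Q$ at the four times $(k\pm1)T$ and $(k'\pm1)T$.

    There are four pieces of trajectory joining $\xi_u$ or $\xi_v$ to $Q$, each of duration between $T/2$ and $3T/2$.
    By Lemma~\ref{lem:rw}(i) and reversibility, each contributes $\gtrsim\#Q\cdot hR/T^2\gtrsim L^{-2}$ after summing over its endpoint in $Q$.
    The middle piece joins two points of $Q$ inside $\{x^1>R\}$, in a time between $T$ and $nT$.
    By Lemma~\ref{lem:rw}(i), it contributes $\gtrsim R^2/(nT)^2$.
    By Lemma~\ref{lem:rw}(ii), each of the two outer pieces contributes $\gtrsim1/L$. Hence
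    \[
        \int_U\int_V\mu(\cG,\ Y_u=\xi_u,\ Y_v=\xi_v)\,dv\,du\gtrsim T^2\cdot L^{-8}\cdot\frac{R^2}{n^2T^2}\cdot L^{-2}=\frac{R^2L^{-10}}{n^2}.
    \]
    By Lemma~\ref{lem:two}, the set of traps in $\cG$ that kill $\xi$ in both $U$ and $V$ has measure $\gtrsim R^2L^{-16}/n^2$.

    All contacts of such a trap occur within time $T$ of $kT$ or $k'T$, and during a single trap excursion.
    So it has no contact in $H$ and exactly one cluster, with support $\{\alpha(k),\alpha(k')\}$.
    Its first contact determines $k$ up to three choices, and its last contact does the same for $k'$.
    Each trap is thus counted for at most nine pairs $(k,k')$, and summing over these pairs proves the lemma.
\end{proof}

For $\mathcal N\subset\mathcal K$, write $X(\mathcal N)$ for the average of $X_{kT}$ over $k\in\mathcal N$.

\begin{lem}\label{lem:average}
    Split a set $\mathcal N\subset\mathcal K$ of $n$ consecutive integers into two sets $\mathcal N_1,\mathcal N_2$, each of size at least $n/3$. Then
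    \[
        \Pt\bigl(\omega(t)\leq R,\ \omega(T)\leq h/4,\ |X(\mathcal N_1)-X(\mathcal N_2)|>5h\bigr)\leq Ct\,e^{-L^2}.
    \]
\end{lem}

\begin{proof}
    By symmetry, consider the case $X^1(\mathcal N_1)-X^1(\mathcal N_2)>5h$.
    Then there is an integer $a\in[-R,R]$ with
    \begin{equation}\label{eq:level}
        X^1(\mathcal N_1)\geq a+2h,\qquad X^1(\mathcal N_2)\leq a-2h.
    \end{equation}
    Fix $a$, fold along $\{x^1=a\}$, and translate as above. On the event in question, $\xi$ is regular.
    For $i=1,2$, define
    \[
        M_{i,\alpha}\coloneqq\sum_{\substack{k\in\mathcal N_i\text{ high}\\ \alpha(k)=\alpha}}\frac{\xi^1_{kT}}{nR},
        \qquad
        m_i\coloneqq\sum_\alpha M_{i,\alpha}\sigma_\alpha,
        \qquad
        M_\alpha\coloneqq M_{1,\alpha}+M_{2,\alpha}.
    \]
    Then $M_\alpha\leq n_\alpha/n$ and $\sum_\alpha M_\alpha\leq1$.
    Discarding the indices that are not high changes each average in \eqref{eq:level} by at most $h$.
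    So \eqref{eq:level} implies $m_1\geq\theta$ and $m_2\leq-\theta$, where $\theta\coloneqq1/(3L^2)$.

    By Lemma~\ref{lem:coupling}, $J(\{\alpha,\alpha'\})\geq4\beta M_\alpha M_{\alpha'}$ for some $\beta\gtrsim R^2L^{-16}\geq L^{22}$.
    Summing over unordered pairs,
    \[
        \sum_{\{\alpha,\alpha'\}}4\beta M_\alpha M_{\alpha'}\one\{\sigma_\alpha=\sigma_{\alpha'}\}=\beta(m_1+m_2)^2+\text{const}.
    \]
    We subtract this sum from the exponent in Proposition~\ref{prop:cluster}; the remaining couplings are still non-negative.
    Thus, given a regular $\xi$, the law of $\sigma$ is proportional to a ferromagnetic function times $\exp(\beta(m_1+m_2)^2)$.
    Lemma~\ref{lem:CW} with $\lambda=L^2$ applies, since $16\lambda^4\theta^{-6}=O(L^{20})$. It gives
    \[
        \PH(m_1\geq\theta,\ m_2\leq-\theta\mid\xi)\leq27L^4e^{-L^2}.
    \]
    Finally we sum over the $O(\sqrt t)$ values of $a$.
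\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:blocks}]
    Split $\mathcal K$ into two intervals whose sizes differ by at most one, and repeat until only singletons remain.
    This gives at most $t$ splittings, in at most $2L$ generations.
    By Lemma~\ref{lem:average}, w.o.p.\ the following holds for all $R$ that satisfy the hypotheses:
    at every splitting, the averages over the two parts differ by at most $5h$.
    The average over either part then differs from the average over their union by at most $5h$. So
    \[
        |X_{kT}-X(\mathcal K)|\leq10Lh,\qquad k\in\mathcal K.
    \]
    Every time in $[0,t]$ is within $2T$ of some $kT$ with $k\in\mathcal K$, and $\omega(2T)\leq h/2$.
    Therefore $\omega(t)\leq(20L+1)h\leq21R/L$.
\end{proof}

\section{Proof of Theorems~\ref{thm:upper} and~\ref{thm:lower}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
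    Let $\delta$ be as in Proposition~\ref{prop:subdiff}, and put $C_1\coloneqq\max\{151,3/\delta\}$.
    We work on the event on which Propositions~\ref{prop:subdiff} and~\ref{prop:blocks} hold.
    The integer $R\coloneqq\omega(t)$ is at most $100\sqrt t$.
    If $R\geq L^{C_1}$, then
    \[
        \omega(T_R)\leq80R^{1-\delta}\leq\frac{R}{4L^2},
    \]
    and Proposition~\ref{prop:blocks} gives $R\leq21R/L$, which is impossible.
    So $\sup_{s\leq t}|X_s|\leq\omega(t)<L^{C_1}$ w.o.p.
    Undoing the change of time replaces $L$ by $\log(\rho t)$, so the theorem holds with $C_*=C_1+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
    Let $R=\varepsilon L/\sqrt{\log L}$. By Proposition~\ref{prop:first}(i) and \eqref{eq:smallball},
    \[
        \Pt\Bigl(\sup_{s\leq t}|X_s|\leq R\Bigr)\leq C\exp\Bigl((C-c\varepsilon^{-2})\,\frac{t\log L}{L^2}\Bigr).
    \]
    For small $\varepsilon$, this is $O(t^{-k})$ for every $k$.
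\end{proof}

\appendix
\section{A Curie--Weiss estimate}\label{sec:CW}

The following lemma was used in the proof of Lemma~\ref{lem:average}.
It states that a strong mean-field interaction prevents two partial magnetisations from pointing in opposite directions,
whatever ferromagnetic weight is added.

\begin{lem}\label{lem:CW}
    Let $\cX$ be a finite set, and let $M_{1,\alpha},M_{2,\alpha}\geq0$ satisfy $\sum_{\alpha\in\cX}(M_{1,\alpha}+M_{2,\alpha})\leq1$.
    Put $m_i\coloneqq\sum_\alpha M_{i,\alpha}\sigma_\alpha$.
    Suppose that the law of $\sigma\in\{\pm1\}^{\cX}$ is proportional to $f(\sigma)\exp(\beta(m_1+m_2)^2)$, with $f$ ferromagnetic.
    If $\theta\in(0,1]$, $\lambda\geq1$ and $\beta\geq16\lambda^4\theta^{-6}$, then
    \[
        \operatorname{Prob}(m_1\geq\theta,\ m_2\leq-\theta)\leq3\theta^{-2}e^{-\lambda}.
    \]
\end{lem}

\begin{proof}
    The law is a mixture of laws in which $f$ is the indicator of one partition.
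    Treating each block as a single spin, we may assume that $f=1$.
    Write $M_\alpha=M_{1,\alpha}+M_{2,\alpha}$, $\varepsilon\coloneqq\theta^2/(2\lambda)$ and $g_0\coloneqq\lambda/\varepsilon$.

    We use the Hubbard--Stratonovich transformation.
    Let $\mathsf N$ be the centred Gaussian law with variance $2\beta$, so that $e^{\beta m^2}=\int e^{gm}\,\mathsf N(dg)$.
    Then $\sigma$ can be sampled in two steps.
    First choose $g$ with law proportional to $\prod_\alpha\cosh(gM_\alpha)\,\mathsf N(dg)$.
    Then choose the spins independently, with means $\tanh(gM_\alpha)$.

    Call $\alpha$ \emph{large} if $M_\alpha>\varepsilon$. There are at most $1/\varepsilon$ large indices.
    If there is at least one, then
    \[
        \operatorname{Prob}(|g|\leq g_0)\leq\frac{e^{g_0}}{\int\cosh(g\varepsilon)\,\mathsf N(dg)}=e^{g_0-\beta\varepsilon^2}\leq e^{-\lambda},
    \]
    because $\beta\geq2\lambda\varepsilon^{-3}$.
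    When $|g|>g_0$, each large spin differs from the sign of $g$ with probability at most $e^{-2\lambda}$.
    So all large spins have the sign of $g$, except with probability at most
    $e^{-\lambda}+\varepsilon^{-1}e^{-2\lambda}\leq2\theta^{-2}e^{-\lambda}$.

    Suppose that $g\geq0$ and that all large spins equal $+1$.
    Then $m_2\leq-\theta$ requires the other spins to contribute at most $-\theta$ to $m_2$.
    Their contribution has non-negative conditional mean, and the squares of their weights add up to at most $\varepsilon$.
    By Hoeffding's inequality, this has conditional probability at most $\exp(-\theta^2/(2\varepsilon))=e^{-\lambda}$.
    If $g<0$, the same argument applies to the event $m_1\geq\theta$.
\end{proof}

\end{document}
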